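\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bbC{\mathbb C}\def\bbD{\mathbb D}\def\bbH{\mathbb H}\def\bbQ{\mathbb Q}
\def\bbR{\mathbb R}\def\bbZ{\mathbb Z}\def\bbA{\mathbb A}\def\bbB{\mathbb B}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cO{\mathcal O}
\def\cP{\mathcal P}\def\cX{\mathcal X}\def\cY{\mathcal Y}
\def\fM{\mathfrak M}\def\fL{\mathfrak L}\def\fp{\mathfrak p}\def\ft{\mathfrak t}
\def\bM{\mathbf M}\def\bP{\mathbf P}\def\bU{\mathbf U}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\ch}{ch}
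\DeclareMathOperator{\pdeg}{pdeg}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Nil}{Nil}\DeclareMathOperator{\MHM}{MHM}
\def\taut{\mathrm{taut}}

\title{On the cohomology ring of character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the cohomology ring of a generic character variety with indivisible multiplicities, with its weight filtration, is the tautological part of the Hodge cohomology of the corresponding quiver variety. The purity conjecture concerns the diagonal of this bigraded ring. We also recover the cohomology ring of the moduli space of stable Higgs bundles from a quiver variety with one vertex.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $\cX$ be the variety of rank $n$ local systems on a punctured Riemann surface with generic semisimple local monodromies. Replacing the relation in the fundamental group by its Lie algebra analogue gives a Nakajima quiver variety $\fM$ of the same dimension. The purity conjecture of \cite{Ha}, \cite{HLRV} says that $H^*(\fM)$ is the pure part of $H^*(\cX)$. This part is now understood: see \cite{SV} and the proof of Proposition \ref{prop:K} below. It is, however, a small piece of $H^*(\cX)$. For instance, it contains neither the odd classes nor the class of the symplectic form. The aim of this work is to recover the whole ring $H^*(\cX)$ from $\fM$.

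Our model is the theorem of Shan, Varagnolo and Vasserot \cite{SVV}, which identifies the equivariant cohomology ring of the moduli space of framed instantons with the part of a center generated by Jucys--Murphy elements. We prove a statement of the same shape, in which the quiver variety supplies the center. The group $\bbC^\times$ acts on $\fM$ and scales the symplectic form with weight $2$. Writing weights as subscripts, consider the ring
\begin{equation}\label{extremal}
\bigoplus_{i,j}H^i(\fM,\Omega^j)_{j-i}\simeq\bigoplus_{i,j}H^i(\fM,\Lambda^jT)_{-i-j}.
\end{equation}
It is the part of the Hochschild cohomology of $\fM$ where the weight is opposite to the degree. For the Springer resolution, the same expression is the center of the principal block of the small quantum group \cite{BL}. The ring \eqref{extremal} contains a subring $\cH(\fM)^\taut$ generated by the K\"unneth components of a universal Chern character, see Definition \ref{df:taut}.

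The closest earlier results that we know are the map from the cohomology of an affine Springer fiber to the center of the small quantum group in \cite{BBSV}, and the mirror equivalences in \cite{MW}, \cite{BBMY}. They treat hypertoric varieties and Springer resolutions, by categorical methods. A different description of $H^*(\cX)$, by Hilbert schemes of the plane, is discussed in \cite{Me3}.

We now describe the contents of the paper. Section 2 collects some facts from Hodge theory. In Section 3 we introduce the moduli spaces and their tautological classes. They depend on the genus $g$, which is arbitrary, and on the multiplicities $\alpha$ of the eigenvalues at the punctures. We assume that $\alpha$ is indivisible, as in the purity conjecture. Our main result is the following.

\medskip
{\bf Theorem 1.} {\sl There is an isomorphism of bigraded rings
$$\bigoplus_{i,j}\gr^W_{2j}H^{i+j}(\cX)\simeq\cH(\fM)^\taut\subseteq\bigoplus_{i,j}H^i(\fM,\Omega^j)_{j-i}.$$
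It takes the curious hard Lefschetz class to a symplectic form on $\fM$. The left hand side is isomorphic to $H^*(\cX)$ as a graded ring.}
\medskip

The link between the two sides is a smooth degeneration $\cX_1$ of $\cX$ in which the local monodromies are unipotent. It has the same cohomology as $\cX$. Its formal neighborhood along the fiber over the trivial local system is the formal neighborhood of the core of $\fM$. Theorem 1 follows from the fact that this neighborhood sees all the cohomology.

\medskip
{\bf Theorem 2.} {\sl A nonzero class in $\gr^j_FH^{i+j}(\cX_1)$ has a nonzero image in $H^i(\cX_1,\Omega^j)$, and this image stays nonzero after completion at the trivial local system.}
\medskip

The proof is in Section 5. We show that the kernel is an ideal which misses the middle degree and is stable under monodromy. By induction on the rank, it vanishes on the exceptional loci of all wall-crossings. Section 4 and the appendix show, using Higgs bundles, that such an ideal is zero. The main published inputs are the generation of the cohomology by tautological classes, two theorems of Mellit, and Kirwan surjectivity. They are stated in Section \ref{sec:inputs}.

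Finally, consider a closed surface of genus $g\geqslant1$ and coprime integers $n\geqslant2$, $\delta$. Let $\cX_{n,\delta}$ be the twisted character variety, which is diffeomorphic to the moduli space of stable Higgs bundles of rank $n$ and degree $\delta$. Its cohomology is a quotient of the free algebra $\bbD_0$ on Markman's generators. Put
$$\fM_g(n)=\Big\{(A_l,B_l,v,w)\,;\,\sum_{l=1}^g[A_l,B_l]+vw=0,\ v\text{ is cyclic}\Big\}\Big/\GL_n.$$
For $g=1$ this is the Hilbert scheme of the plane. There is a tautological homomorphism $\sigma_0$ from $\bbD_0$ to the Hodge cohomology of $\fM_g(n)$. Let $e$ be the $(n-1)$-th Chern class of the rank $n$ tautological bundle.

\medskip
{\bf Theorem 3.} {\sl We have $H^*(\cX_{n,\delta})\simeq\bbD_0/\{f\,;\,e\,\sigma_0(f)=0\}$.}
\medskip

We do not prove that the inclusion in Theorem 1 is an equality. That statement would be an analogue of the conjecture of Lachowska and Qi \cite{LQ}, see Remark \ref{rk:open}.

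\section{Generalities}

Varieties are complex, and cohomology has complex coefficients.

\subsection{Hodge cohomology}

\subsubsection{The edge map}
For a smooth variety $Y$, put $\cH(Y)=\bigoplus_{i,j}H^i(Y,\Omega^j_Y)$. If $\bar Y$ is a compactification with normal crossings boundary, then $\gr_F^jH^{i+j}(Y)=H^i(\bar Y,\Omega^j(\log))$. Restriction to $Y$ gives a functorial ring homomorphism
$$\phi:\gr_FH^*(Y)\to\cH(Y).$$
It is injective for $i=0$, and bijective if $Y$ is projective. Deligne's theory \cite{De} applies to smooth simplicial varieties. So $\phi$ is also defined for a finite diagram of smooth quotient stacks, whose cohomology is by definition that of its homotopy colimit.

\subsubsection{Germs}
Let $p:Y\to S$ be a projective morphism to an affine variety with a base point $0$. Let $\hat\cH(Y)$ be the completion of the $\cO(S)$-module $\cH(Y)$ at $0$. By the theorem on formal functions, it depends only on the formal neighborhood of $p^{-1}(0)$. Let
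$$\hat\phi:\gr_FH^*(Y)\to\hat\cH(Y)$$
be the induced map and let $K(Y)$ be its kernel. We say that $Y$ is \emph{local} if $K(Y)=0$.

\begin{lemma}\label{lem:germ}
(a) $K(Y)$ is an ideal. It is preserved by pull-back along morphisms which cover pointed morphisms of the bases.

(b) A morphism $p_*\bbQ_Y\to p'_*\bbQ_{Y'}[2c](c)$ in $D^b\MHM(S)$ takes $K(Y)$ into $K(Y')$. In particular, this holds for Gysin maps over $S$.

(c) Products of local varieties, and projective bundles over them, are local.

(d) Assume that $H^*(p^{-1}(0))$ is pure. A class of Hodge type $(i,i)$ in $H^{2i}(Y)$ which is killed by $\hat\phi$ restricts to zero on $p^{-1}(0)$.
\end{lemma}

\begin{proof}
Part (a) is clear. For (b), let $\iota:S\to\bar S$ be a compactification and let $M\in D^b\MHM(S)$. We have $\gr_FH^*(S,M)=H^*(\bar S,\gr_F\mathrm{DR}(\iota_*M))$. Restricting to $S$ gives a map to the $\cO(S)$-module $H^*(S,\gr_F\mathrm{DR}(M))$ which is functorial in $M$. The functor $\gr_F\mathrm{DR}$ commutes with projective direct images \cite{Sa}. Hence this map is $\phi$ when $M=p_*\bbQ_Y$.

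Part (c) follows from the K\"unneth and projective bundle formulas, and from the injectivity of $\hat\cH(Y)\otimes\hat\cH(Y')\to\hat\cH(Y\times Y')$. For (d), purity implies that $H^*(p^{-1}(0))$ embeds in the cohomology of a resolution of $p^{-1}(0)$. This resolution is projective, so its edge map is bijective.
\end{proof}

\subsection{Semiprojective varieties}
A smooth quasi-projective $\bbC^\times$-variety $Y$ is \emph{semiprojective} if its fixed locus is proper and $\lim_{z\to0}zy$ exists for all $y$. Its \emph{core} is the set of points which also have a limit at $\infty$. We use the following result of \cite[sec.~1.3]{HRV}, see also the appendix of \cite{CBV}.

\begin{lemma}\label{lem:semi}
The restriction from $H^*(Y)$ to the cohomology of the core is an isomorphism, and both are pure. If $Y$ has a smooth equivariant morphism to a vector space with positive weights, then the restriction to any fiber is an isomorphism.\qed
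\end{lemma}

\subsection{Lefschetz operators}
Let $H=\bigoplus H^{i,j}$ be a finite dimensional bigraded algebra, graded commutative for the total degree. Let $\omega\in H^{0,2}$ be such that $\omega^l:H^{i,d-l}\to H^{i,d+l}$ is bijective for all $i$ and all $l\geqslant0$. Complete $\omega$ to an $\mathfrak{sl}_2$-triple $(\omega,h,\Lambda)$, where $h=j-d$ on $H^{i,j}$.

\begin{lemma}\label{lem:sl2}
A derivation $N$ of bidegree $(1,-1)$ preserves each ideal stable under $\Lambda$.
\end{lemma}

\begin{proof}
Let $x$ be the multiplication by $N(\omega)$. We have $[\omega,N]=-x$ and $[\omega,[x,\Lambda]]=[x,h]=-x$. Thus $N-[x,\Lambda]$ is a highest weight vector of weight $-1$ in $\mathrm{End}(H)$. Hence $N=[x,\Lambda]$.
\end{proof}

\section{The tautological rings}

\subsection{The moduli spaces}

\subsubsection{Types}
Fix a smooth projective curve $C$ of genus $g$ and a reduced divisor $D=p_1+\dots+p_k$ with $k\geqslant1$. Fix a finite set $J=J_1\sqcup\dots\sqcup J_k$. A \emph{type} of rank $n$ is a vector $\alpha\in\mathbb N^J$ whose sum over each $J_s$ is $n$. A \emph{subtype} of $\alpha$ is a type $\beta\leqslant\alpha$ other than $0$ and $\alpha$. From now on $\alpha$ is indivisible and has positive entries. It is \emph{regular} if all its entries are $1$.

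Put $\ft=\{\lambda\in\bbC^J\,;\,\lambda\cdot\alpha=0\}$, and define $\ft_\bbR$, $\ft_\bbZ$ similarly. An element $\lambda\in\ft$ is \emph{generic} if $\lambda\cdot\beta\notin\bbZ$ for all subtypes $\beta$, and $\lambda_j-\lambda_{j'}\notin\bbZ$ for all $j\neq j'$ in the same $J_s$. Then $q=\exp(-2\pi\sqrt{-1}\,\lambda)$ is generic in the sense of \cite{HLRV}. Each generic $q$ arises in this way, because $\alpha$ is indivisible. An element $\theta\in\ft_\bbR$ is \emph{small} if $\sum_j\alpha_j|\theta_j|<1/2$.

A \emph{$\theta$-flag} at $p_s$ in a vector space is a filtration whose graded pieces $L_j$ are labeled by $J_s$, the deeper steps having the larger $\theta_j$. We require $\dim L_j=\alpha_j$. Given such flags for all $s$, each subspace inherits a type.

\subsubsection{Character varieties and quiver varieties}
Let $\theta$ be small and generic. The group $\Gamma=\pi_1(C\setminus D)$ has generators $a_l,b_l,c_s$ with the relation $\prod_l(a_l,b_l)\prod_sc_s=1$. Consider representations of $\Gamma$ on $\bbC^n$, with a $\theta$-flag at each $p_s$, such that $c_s$ preserves the $s$-th flag and acts on $L_j$ by $q_j$. Such an object is \emph{stable} if $\theta\cdot\beta<0$ for the type $\beta$ of each proper nonzero subrepresentation. Let $\cX_q^\theta$ be the moduli space of stable objects. It is smooth of dimension
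$$2d=n^2(2g-2+k)-\sum_j\alpha_j^2+2,$$
and these spaces form a smooth family as $q$ varies. They are projective over $\cY=\Hom(\Gamma,\GL_n)/\!/\GL_n$, whose base point is the trivial representation. For generic $q$ there are no subobjects, and $\cX^\theta_q$ is the character variety $\cX$ of the introduction. We write $\cX_1=\cX_1^\theta$.

Next, let $\fp$ be the graded Lie algebra generated by $A_l,B_l$ of degree $1$ and $X_s$ of degree $2$, with the relation
$$\sum_l[A_l,B_l]+\sum_sX_s=0.$$
Let $\fM$ be the moduli space of stable representations of $\fp$ with $\theta$-flags, such that $X_s$ preserves the $s$-th flag and acts by zero on its graded pieces. This is the Nakajima quiver variety of the quiver with $k$ legs and $g$ loops at the central vertex, see \cite[sec.~7]{Na}, \cite[sec.~2.2]{HLRV}. It is smooth of dimension $2d$ and projective over the affine quotient of the space of representations of $\fp$. The grading of $\fp$ makes it semiprojective, with a symplectic form of weight $2$. The core $\fL$ consists of the nilpotent representations.

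\subsubsection{Higgs bundles}
Now let $\theta\in\ft_\bbR$ be arbitrary, with distinct entries modulo $\bbZ$ on each $J_s$. Write $\theta=\bar\theta+\nu$, where $\nu\in\bbZ^J$ and the entries of $\bar\theta$ lie in $[-1/2,1/2)$. A \emph{$\theta$-Higgs bundle} with residue $\lambda$ consists of
\begin{itemize}
\item a vector bundle $E$ on $C$, with a $\bar\theta$-flag in each fiber $E_{p_s}$,
\item a map $\Phi:E\to E\otimes\Omega_C(D)$ whose residues preserve the flags and act on $L_j$ by $\lambda_j$.
\end{itemize}
The parabolic degree of a subbundle $G$ of type $\beta$ is $\pdeg G=\deg G+\bar\theta\cdot\beta$. The Higgs bundle is \emph{stable} if $\pdeg E=0$ and $\pdeg G<0$ for each proper nonzero invariant subbundle $G$.

The interval $[-1/2,1/2)$ may be replaced by any of its translates. This replaces $E$ by an elementary modification, and it changes neither the spaces $L_j$, nor the parabolic degrees, nor the class
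\begin{equation}\label{chtheta}
\ch(E)-\sum_j\nu_j\ch(L_j)\,[\mathrm{pt}].
\end{equation}

For generic $\theta$, let $\bM^\theta\to\ft$ be the moduli space of stable $\theta$-Higgs bundles with its residue map. This map is smooth. The Hitchin map from $\bM^\theta$ to $\bbB=\ft\times\bigoplus_mH^0(\Omega_C(D)^m)$ is proper \cite{Yo}. So $\bM^\theta$ is semiprojective, and Lemma \ref{lem:semi} identifies its cohomology with that of each fiber $\bM^\theta_\lambda$. The locus $\Phi=0$ is the moduli space $\cN^\theta$ of stable parabolic bundles. It is smooth and projective, of dimension $d$ if it is not empty.

\begin{lemma}\label{lem:shift}
Assume that $\theta'_j-\theta_j=\theta'_{j'}-\theta_{j'}$ whenever $j,j'\in J_s$ and $\lambda_j=\lambda_{j'}$. Then there is an exact equivalence between $\theta$-Higgs bundles and $\theta'$-Higgs bundles with residue $\lambda$, valid in families. It preserves the $L_j$ and the class \eqref{chtheta}. It adds $(\theta'-\theta)\cdot\beta$ to the parabolic degree of an object of type $\beta$.
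\end{lemma}

\begin{proof}
Move $\theta$ to $\theta'$ along a segment. When a weight leaves the interval, make an elementary modification. When two weights at $p_s$ meet modulo $\bbZ$, the corresponding eigenvalues of the residue differ. So the two steps of the flag can be exchanged in a unique way compatible with the residue.
\end{proof}

\subsection{Tautological classes}

\subsubsection{Generators}
Fix $\epsilon\in\bbZ^J$ with $\epsilon\cdot\alpha=1$. Each of our moduli spaces has a universal family, with graded pieces $\cL_j$. We normalize it so that $\bigotimes_j(\det\cL_j)^{\epsilon_j}$ is trivial. Let $\bbD$ be the free graded commutative algebra on the symbols
$$\mathsf c_{m,j}\ \ (m\geqslant1),\qquad\mathsf a_{m,\gamma}\ \ (m\geqslant1),\qquad\mathsf b_m\ \ (m\geqslant2),$$
of bidegrees $(m,m)$, $(m-1,m)$, $(m-2,m)$. Here $j\in J$, and $\gamma$ runs over a basis of $H_1(C)$. Define $\tau^\theta:\bbD\to H^*(\bM^\theta)$ as follows. It takes $\mathsf c_{m,j}$ to $\ch_m(\cL_j)$. It takes $\mathsf a_{m,\gamma}$ and $\mathsf b_m$ to the slant products with $\gamma$ and $[C]$ of the degree $2m$ part of the class \eqref{chtheta} of the universal family.

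For $\nu\in\bbC^J$, let $N_\nu$ be the derivation of $\bbD$ which takes $\mathsf b_m$ to $\sum_j\nu_j\mathsf c_{m-1,j}$ and kills the other generators. It has bidegree $(1,-1)$. Put $T_\nu=\exp N_\nu$. For $\nu\in\ft_\bbZ$ we have $\bM^{\theta+\nu}=\bM^\theta$ and
\begin{equation}\label{translation}
\tau^{\theta+\nu}=\tau^\theta\circ T_{-\nu}.
\end{equation}

Let $\lambda$ be generic or close to zero, and let $q=\exp(-2\pi\sqrt{-1}\,\lambda)$. Deligne's extension with residues $\lambda$ identifies $\cX^\theta_q$ analytically with the moduli space of stable parabolic connections of degree $0$ with these residues. The same formulas define $\tau:\bbD\to H^*(\cX^\theta_q)$.

\subsubsection{Known results}\label{sec:inputs}
In the following statements $\theta$ and $q$ are generic.
\begin{itemize}
\item[(R1)] The map $\tau^\theta$ is surjective. This is the parabolic form of Markman's theorem \cite{Ma}, see \cite{HMMS} and \cite[thm.~4.1]{Me3}.
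\item[(R2)] There is a class $\omega\in\gr^W_4H^2(\cX_q)$ such that the map $\omega^l:\gr^W_{2d-2l}H^m(\cX_q)\to\gr^W_{2d+2l}H^{m+2l}(\cX_q)$ is bijective for all $l,m\geqslant 0$. This is the curious hard Lefschetz theorem \cite[sec.~1.5]{Me2}.
\item[(R3)] Let $\bbH_\alpha(z,w)=\bbH_\alpha(w,z)=\bbH_\alpha(-z,-w)$ be the polynomial of \cite{HLRV}. The compactly supported Poincar\'e polynomial of $\cX_q$ is $t^{2d}\,\bbH_\alpha(-1,t)$, see \cite{Me1}. That of $\fM$ is $t^{2d}\,\bbH_\alpha(0,t)$, see \cite[thm.~1.3.1]{HLRV} and \cite{CBV}. In particular, $\dim H^{2d}(\cX_q)=\dim H^*(\fM)$.
\item[(R4)] The ring $H^*(\fM)$ is generated by the Chern classes of the bundles $\cL_j$, see \cite{MN}. We use this only for regular $\alpha$.
\end{itemize}

\subsubsection{The ring $H$}

\begin{proposition}\label{prop:H}
(a) The kernel $I$ of $\tau^\theta$ does not depend on the generic element $\theta$. It is stable under $N_\nu$ and $T_\nu$ for all $\nu\in\ft$.

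(b) If $\lambda$ is zero or generic, then $\tau$ identifies $H=\bbD/I$ with $H^*(\cX^\theta_q)$.

(c) The ideal $I$ is bigraded. For $q=1$ we have $H^{i,j}=F^j\cap W_{2j}\cap H^{i+j}(\cX_1)$. For generic $q$ we have $H^{i,j}\simeq\gr^W_{2j}H^{i+j}(\cX_q)$, compatibly with products. In both cases the cohomology is of Hodge--Tate type.
\end{proposition}

\begin{proof}
(a) We may compute the kernel on $\bM^\theta_\lambda$ with $\lambda$ generic. By the residue theorem there are no subobjects. So Lemma \ref{lem:shift} identifies these spaces, with their tautological classes, for all $\theta$. By \eqref{translation} the ideal $I$ is stable under $T_\nu$ for $\nu\in\ft_\bbZ$. Taking logarithms gives the claim.

(b) Consider the moduli space of stable parabolic $t$-connections of degree $0$ with residues $t\lambda$, see \cite{Al}. It is smooth over the $t$-line, with fibers $\bM^\theta_0$ at $t=0$ and $\cX_q^\theta$ at $t=1$. By Lemma \ref{lem:semi} and (R1), it is enough to check that it is semiprojective. The fixed locus is closed in the zero fiber of the Hitchin map, so it is proper.

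Limits exist by Simpson's argument \cite{Si}, which we recall for $t\neq0$. Consider the finite filtrations by subbundles with $\nabla G_i\subseteq G_{i+1}\otimes\Omega_C(D)$. A repeated proper step is invariant, hence has negative parabolic degree. So we can choose $G$ maximizing $\sum_i\pdeg G_i$. Suppose that $\gr G$ had a destabilizing graded Higgs subbundle $\bigoplus_i G''_i$. Replacing $G_i$ by the preimage of $G''_{i+1}$ would increase the sum. Thus $\gr G$ is stable, and it is the limit.

(c) We adapt the method of Shende \cite{Sh}. Let $P_s\subseteq\GL_n$ be the stabilizer of a flag at $p_s$, let $M_s$ be its Levi quotient, and let $Z_s$ be the center of $M_s$. Consider the diagram
$$\cB=\Big(B\!\GL_n\leftarrow\bigsqcup_sBP_s\to\bigsqcup_sBM_s\Big).$$
The right arrow is an isomorphism in cohomology. Hence $H^*(\cB)=H^*(B\!\GL_n)$, and we have classes $\ch_m\in H^{2m}(\cB)$ of type $(m,m)$.

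Let $\Sigma^\circ$ be a finite simplicial model of $C$ with $k$ discs removed. For $q=1$, the universal family gives an algebraic map of diagrams
\begin{equation}\label{Sigma}
\cX_1\times\Sigma\to\cB,\qquad\Sigma=\Big(\Sigma^\circ\leftarrow\bigsqcup_sS^1\to\bigsqcup_s\mathrm{pt}\Big).
\end{equation}
The diagram $\Sigma$ has the homotopy type of $C$. The pull-back of $\ch_m$ is the Chern character of Deligne's extension, since the latter is glued in by contracting the unipotent radical of $P_s$. The homology of $\Sigma$ has type $(0,0)$. Therefore $\tau(\bbD^{i,j})\subseteq F^j\cap W_{2j}$.

In Deligne's splitting, $F^j\cap W_{2j}$ is the sum of the $I^{a,b}$ with $a\geqslant j$ and $a+b\leqslant2j$. Since $\tau$ is onto, we get $I^{a,b}=0$ for $a<b$, hence for $a\neq b$ by symmetry. So $F^j\cap W_{2j}=I^{j,j}$, which proves (c) for $q=1$.

For generic $q$, replace the $s$-th point in $\Sigma$ by $S^1\times Z_s$ with a disc attached along $S^1\times\{1\}$. Glue the $s$-th boundary circle to $S^1\times\{q|_{J_s}\}$. We get a diagram $\Sigma_q$ and an algebraic map $\cX_q\times\Sigma_q\to\cB$, the monodromy over $z\in Z_s$ being $z$. The path $\exp(-2\pi\sqrt{-1}\,u\lambda)$, $u\in[0,1]$, defines a map $C\to\Sigma_q$ along which we recover Deligne's extension.

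Let $t_j\in H_2(\Sigma_q)$ be the product of $S^1$ with the $j$-th coordinate circle of $Z_s$. The classes $[C]$ and $t_j$ span an extension of $\bbQ(0)$ by copies of $\bbQ(1)$. So $[C]+\sum_j\kappa_jt_j$ lies in $F^0\cap W_0$ for some $\kappa\in\bbC^J$. With suitable orientations, the slant product of $\ch_m$ with $t_j$ is $\ch_{m-1}(\cL_j)$. Hence $\tau T_\kappa(\bbD^{i,j})\subseteq F^j\cap W_{2j}$. As above, $W_{2j}$ is the sum of the spaces $\tau T_\kappa(\bbD^{*,j'})$ with $j'\leqslant j$. This is also the sum of the spaces $\tau(\bbD^{*,j'})$ with $j'\leqslant j$. Since $I$ is bigraded, the claim follows.
\end{proof}

\subsection{The Hodge cohomology of the quiver variety}

\subsubsection{The formal isomorphism}
Let $U$ be the prounipotent group associated with the completion of $\fp$. The next lemma is a standard fact on expansions of surface groups, see, e.g., \cite{AKKN}.

\begin{lemma}\label{lem:rho}
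There is a homomorphism $\rho:\Gamma\to U$ such that $\rho(c_s)=g_se^{X_s}g_s^{-1}$ for some $g_s\in U$, and such that $\log\rho(a_l)=A_l$, $\log\rho(b_l)=B_l$ modulo degrees $\geqslant2$. It identifies $U$ with the prounipotent completion of $\Gamma$.
\end{lemma}

\begin{proof}
The elements $e^{A_l}$, $e^{B_l}$, $e^{X_s}$ satisfy the relation of $\Gamma$ modulo degrees $\geqslant3$. Suppose that the relation holds modulo degrees $\geqslant m$, with $m\geqslant3$. The error in degree $m$ has the form $\sum_l([A_l,u_l]+[B_l,v_l])+\sum_s[X_s,w_s]$. It is removed by multiplying $\rho(b_l)$, $\rho(a_l)$, $g_s$ by $e^{-u_l}$, $e^{v_l}$, $e^{w_s}$. This defines $\rho$ by induction. Both $\Gamma$ and $\fp$ are free on $2g+k-1$ generators, and $\rho$ gives an isomorphism of their abelianizations over $\bbC$. The last claim follows.
\end{proof}

Thus, over any base, nilpotent representations of $\fp$ are the same as unipotent representations of $\Gamma$. Move the $s$-th flag by $g_s$. This preserves the types of the subrepresentations, hence stability. We obtain an isomorphism
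\begin{equation}\label{formal}
\hat\fM\simeq\hat\cX_1
\end{equation}
between the completions along $\fL$ and along the fiber over the base point of $\cY$. It identifies the bundles $\cL_j$. In particular,
$$\hat\cH(\cX_1)=\bigoplus_{i,j}\prod_wH^i(\fM,\Omega^j)_w\supseteq\cH(\fM).$$

\subsubsection{The tautological subring}
Each $X_s$ gives a map $\mathbb G_a\to U$. Consider the diagram
$$\Sigma_U=\Big(BU\leftarrow\bigsqcup_sB\mathbb G_a\to\bigsqcup_s\mathrm{pt}\Big).$$
As $\fp$ is free, the Mayer--Vietoris sequence reads
$$0\to H^1(\Sigma_U,\cO)\to(\fp/[\fp,\fp])^*\to\bbC^k\to H^2(\Sigma_U,\cO)\to0,$$
where the middle map is the evaluation on the elements $X_s$. So $H^l(\Sigma_U,\cO)$ is homogeneous of degree $l$ for the grading of $\fp$. Moreover, $\rho$ and the $g_s$ give a map $\Sigma\to\Sigma_U$ which induces an isomorphism $H^*(\Sigma_U,\cO)\simeq H^*(C)$.

Let $\fM_{(r)}$ be the $r$-th infinitesimal neighborhood of $\fL$. The Lie algebra $\fp$ acts nilpotently on the universal bundle over $\fM_{(r)}$, so we have a map $\fM_{(r)}\times\Sigma_U\to\cB$. Pull back the class $\phi(\ch_m)\in H^m(\cB,\Omega^m)$, keep the differential forms along $\fM_{(r)}$, and take the limit over $r$. We get an element of
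$$\bigoplus_{l=0}^2\Big(\prod_wH^{m-l}(\fM,\Omega^m)_w\Big)\otimes H^l(\Sigma_U,\cO).$$
The map to $\cB$ is invariant when we scale $\fM$ by $z$ and $\fp$ by $z^{-1}$. Hence the $l$-th K\"unneth component has weight $w=l$.

\begin{definition}\label{df:taut}
Let $\sigma:\bbD\to\cH(\fM)$ be the homomorphism which takes $\mathsf c_{m,j}$ to $\ch_m(\cL_j)$, and takes $\mathsf a_{m,\gamma}$, $\mathsf b_m$ to the slant products of this element with $\gamma$, $[C]$. Its image is denoted by $\cH(\fM)^\taut$.
\end{definition}

The image is defined in terms of $\fM$ alone, and does not depend on $\rho$.

\begin{proposition}\label{prop:sigma}
We have $\sigma(\bbD^{i,j})\subseteq H^i(\fM,\Omega^j)_{j-i}$ and $\sigma=\hat\phi\circ\tau$. In particular, $\sigma$ factors through $H$, and its kernel in $H$ is $K(\cX_1)$.
\end{proposition}

\begin{proof}
We have checked the first claim on the generators. Under \eqref{formal}, the restriction of \eqref{Sigma} to $\fM_{(r)}\times\Sigma$ is the composition $\fM_{(r)}\times\Sigma\to\fM_{(r)}\times\Sigma_U\to\cB$. So the second claim follows from the functoriality of $\phi$. The last one follows from Proposition \ref{prop:H}, which identifies $H$ with $\gr_FH^*(\cX_1)$.
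\end{proof}

\section{Wall-crossing}\label{sec:walls}

In this section $\alpha$ is regular and $k\geqslant2$. We view an element of $H$ as a class on each $\bM^\theta$.

\subsection{The exceptional loci}
A \emph{wall} is a hyperplane of $\ft_\bbR$ on which $\theta\cdot\alpha'$ equals a given integer, for some subtype $\alpha'$. It determines the pair $\{\alpha',\alpha''\}$, where $\alpha''=\alpha-\alpha'$. It is not one of the hyperplanes $\theta_j-\theta_{j'}\in\bbZ$ with $j,j'\in J_s$. We say that $\theta$ is \emph{subgeneric} if it lies on one wall and on no other hyperplane of either kind.

Let $\theta$ be subgeneric. Choose generic elements $\theta^\pm$ close to $\theta$, with $(\theta^+-\theta)\cdot\alpha'<0<(\theta^--\theta)\cdot\alpha'$. The $\theta$-stable objects form an open subset $\bU$ of both $\bM^{\theta^+}$ and $\bM^{\theta^-}$. It contains the fibers over generic $\lambda$. As in \cite{Th}, the complement of $\bU$ in $\bM^{\theta^+}$ consists of the nonsplit extensions
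$$0\to E'\to E\to E''\to0$$
of $\theta$-stable objects of types $\alpha'$ and $\alpha''$. The space $\Hom(E'',E')$ is zero. So is $\Ext^2(E'',E')$, which is dual to $\Hom(E',E'')$. Thus these extensions form a projective bundle $\bP^\theta_{\alpha'}$ over the product of the moduli spaces of types $\alpha'$ and $\alpha''$. The map $\bP^\theta_{\alpha'}\to\bM^{\theta^+}\setminus\bU$ is bijective and proper, hence a homeomorphism.

\begin{lemma}\label{lem:walls}
The kernel $I_{\alpha'}$ of $H\to H^*(\bP^\theta_{\alpha'})$ is the same for all subgeneric $\theta$ with $\theta\cdot\alpha'=0$. On a parallel wall the kernel is $T_\nu I_{\alpha'}$ for some $\nu\in\ft_\bbZ$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:semi} and the projective bundle formula, we may fix any residue $\lambda$ with $\lambda\cdot\alpha'=0$. Since $k\geqslant2$, we may choose $\lambda$ generic for $\alpha'$ and for $\alpha''$, with distinct entries on each $J_s$. Then Lemma \ref{lem:shift} gives the first claim. The second one follows from \eqref{translation}.
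\end{proof}

We say that $\xi\in H$ \emph{vanishes on the walls} if it restricts to zero on all the spaces $\bP^\theta_{\alpha'}$.

\subsection{Classes which vanish on the walls}

\begin{lemma}\label{lem:cross}
Assume that $\xi$ vanishes on the walls. Let $V$ be a smooth irreducible projective variety. Let $f^\pm:V\to\bM^{\theta^\pm}$ be morphisms which agree on a dense open subset mapping to $\bU$. Then $f^{+*}\xi=f^{-*}\xi$.
\end{lemma}

\begin{proof}
Let $h:\bU\to\bbB$ be the Hitchin map. Since both $\bM^{\theta^\pm}$ are proper over $\bbB$, we have
$$H^*(\bM^{\theta^+},\bM^{\theta^+}\setminus\bU)=H^*(\bbB,h_!\bbC_\bU)=H^*(\bM^{\theta^-},\bM^{\theta^-}\setminus\bU).$$
By hypothesis, the class $\xi$ on $\bM^{\theta^+}$ lifts to an element $\bar\xi$ of this group. The image of $\bar\xi$ in $H^*(\bM^{\theta^-})$ agrees with $\xi$ on a generic fiber $\bM_\lambda^{\theta^-}\subseteq\bU$. By Lemma \ref{lem:semi} it is equal to $\xi$.

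By separatedness, $f^+$ and $f^-$ have the same preimage $V^\circ$ of $\bU$, and they agree there. Both $f^{\pm*}\xi$ are the image of the pull-back of $\bar\xi$ to $H^*_c(V^\circ)$.
\end{proof}

\begin{definition}
Let $V$ be a smooth irreducible projective variety. A morphism $f:V\to\bM^\theta_\lambda$ is \emph{split} if there is a proper nonempty subset $S\subset J_1$ such that
\begin{itemize}
\item $\lambda_j\neq\lambda_{j'}$ for all $j\in S$ and $j'\in J_1\setminus S$,
\item the object over a geometric generic point of $V$ has an invariant subbundle whose type restricts on $J_1$ to the indicator function $1_S$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:split}
If $\xi$ vanishes on the walls and $f$ is split, then $f^*\xi=0$.
\end{lemma}

\begin{proof}
For $u\geqslant0$, put $\theta_u=\theta+u\,(1_S-\frac{|S|}n1_{J_1})$. After a small change of $\theta$, this half-line meets the walls only at subgeneric points. Lemma \ref{lem:shift} transports the family over $V$ to each $\theta_u$ without changing the tautological classes. Stability can change only on a wall.

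Suppose that the generic object stays stable across a wall. We get a rational map from $V$ to the next moduli space. Its image lies in one Hitchin fiber, so it becomes a morphism after a resolution $V'\to V$. Since $H^*(V)\to H^*(V')$ is injective, Lemma \ref{lem:cross} allows us to replace $f$ by this morphism.

The parabolic degree of the given subbundle grows linearly in $u$, with slope $|S|(n-|S|)/n$. So the generic object becomes unstable after finitely many walls. At that wall the morphism lands in the complement of $\bU$, where $\xi$ vanishes.
\end{proof}

The following is proved in the appendix. It is in the spirit of the generation theorem of \cite{SaS} for the Hall algebra of nilpotent Higgs sheaves.

\begin{proposition}\label{prop:span}
Let $\theta$ be generic.

(a) The restriction $H\to H^*(\cN^\theta)$ is surjective.

(b) The homology of $\bM^\theta$ is spanned by the images of $H_*(\cN^\theta)$ and of the spaces $H_*(V)$, for all split morphisms $V\to\bM^\theta_\lambda$ and all $\lambda$.
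\end{proposition}

\begin{proposition}\label{prop:detect}
Let $K\subseteq H$ be a graded ideal which is zero in degree $2d$, and whose elements vanish on the walls. Then $K=0$.
\end{proposition}

\begin{proof}
Let $\xi\in K$. For each $\eta\in H$, the degree $2d$ part of $\xi\eta$ is zero. So its integral over $\cN^\theta$ is zero. By Proposition \ref{prop:span}(a) and Poincar\'e duality, $\xi$ restricts to zero on $\cN^\theta$. By Lemma \ref{lem:split} and Proposition \ref{prop:span}(b), it pairs to zero with all of $H_*(\bM^\theta)$.
\end{proof}

\section{The main theorems}

\subsection{The kernel}
Assume that $\alpha$ is regular and $k\geqslant2$. For $\theta$ small and generic, put $K^\theta=K(\cX_1^\theta)$. It is a bigraded ideal of $H$.

\begin{proposition}\label{prop:K}
(a) The ideal $K^\theta$ does not depend on $\theta$.

(b) It is zero in degree $2d$.

(c) It is stable under $T_\nu$ for all $\nu\in\ft$.
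\end{proposition}

\begin{proof}
(a) Choose $\nu\in\ft_\bbZ$ such that $q=z^\nu$ is generic for all but finitely many $z\in\bbC^\times$. Let $R$ be the set of these $z$, together with $1$. The varieties $\cX^\theta_{z^\nu}$ form a family which is smooth over $R$ and projective over $\cY\times R$. Its restriction to $R\setminus\{1\}$ does not depend on $\theta$.

Take nearby cycles at $z=1$. They commute with the projective direct image, and they preserve the constant sheaf of a smooth family. For any small generic $\theta$, $\theta'$ we get an isomorphism
$$p_*\bbQ_{\cX_1^\theta}\simeq p_*\bbQ_{\cX_1^{\theta'}}\quad\text{in }D^b\MHM(\cY).$$
Over a small disc around $1$, Deligne's extension defines the tautological classes on both families, and they agree over the punctured disc. Hence this isomorphism induces the identity of $H$. Now apply Lemma \ref{lem:germ}(b).

(b) We may assume that $H\neq0$. By (R2) and Proposition \ref{prop:H}, there is a class $\omega\in H^{0,2}$ as in Section 2.3. Since $H^{i,j}=0$ for $j<i$, the degree $2d$ part of $H$ is
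\begin{equation}\label{middle}
\bigoplus_iH^{i,2d-i}=\bigoplus_i\omega^{d-i}H^{i,i}.
\end{equation}
By (R4) and \eqref{formal}, the restriction map $\bigoplus_iH^{i,i}\to H^*(\fL)=H^*(\fM)$ is onto. By (R3) and \eqref{middle}, both sides have the same dimension. So this map is bijective, which is the purity conjecture for $\alpha$. In particular, $\fM$ is connected and nonempty. By Lemma \ref{lem:germ}(d), the map $\sigma$ is injective on each $H^{i,i}$.

Next, $\omega^d\neq0$, so $\phi(\omega)^d$ is a nonzero form on the smooth connected variety $\cX_1$. Its germ $\sigma(\omega)^d$ is therefore nonzero. It is a top degree form of weight $2d$ on $\fM$. Its ratio to the symplectic volume form is a $\bbC^\times$-invariant function, hence a nonzero constant. Thus $\sigma(\omega)$ is nondegenerate, and
\begin{equation}\label{HL}
\sigma(\omega)^l:\Omega^{d-l}_\fM\to\Omega^{d+l}_\fM
\end{equation}
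is an isomorphism for all $l\geqslant0$. It follows that $\sigma$ is injective on $\omega^{d-i}H^{i,i}$. By \eqref{middle}, this proves (b).

(c) By \eqref{HL}, the ring $\cH(\fM)$ is a locally finite $\mathfrak{sl}_2$-module. The map $\sigma:H\to\cH(\fM)$ intertwines $\omega$ and $h$, hence also $\Lambda$. So $K^\theta$ is stable under $\Lambda$. By Proposition \ref{prop:H}(a), the derivation $N_\nu$ acts on $H$. By Lemma \ref{lem:sl2} it preserves $K^\theta$.
\end{proof}

\subsection{Proof of Theorem 2}

\subsubsection{The regular case}
Assume that $\alpha$ is regular and $k\geqslant2$. We prove that $K=K^\theta$ is zero, by induction on $n$. By Propositions \ref{prop:detect} and \ref{prop:K}(b), it is enough to show that $K$ vanishes on the walls. For $n=1$ there are no walls. In general, by Lemma \ref{lem:walls} and Proposition \ref{prop:K}(c), it is enough to show that $K\subseteq I_{\alpha'}$ for each subtype $\alpha'$.

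Choose a small subgeneric $\theta$ with $\theta\cdot\alpha'=0$. Let $\cX'_1$, $\cX''_1$ be the unipotent character varieties of types $\alpha'$, $\alpha''$. They are local by induction. Let $\cP\to\cX'_1\times\cX_1''$ be the projective bundle of nonsplit extensions. It is local by Lemma \ref{lem:germ}(c), and it maps to $\cX_1^{\theta^+}$.

By Proposition \ref{prop:K}(a) we have $K=K(\cX_1^{\theta^+})$. By Lemma \ref{lem:germ}(a), an element $\xi\in K\cap H^{i,j}$ restricts to zero in $\gr_F^jH^{i+j}(\cP)$. Its restriction lies in $F^j\cap W_{2j}$, and $H^*(\cP)$ is of Hodge--Tate type. Hence $\xi$ restricts to zero in $H^*(\cP)$.

Finally, form the same projective bundle for $t$-connections with zero residues. It is smooth over the $t$-line and semiprojective. Its fibers at $1$ and $0$ are $\cP$ and the part of $\bP^\theta_{\alpha'}$ with $\lambda=0$. By Lemma \ref{lem:semi} we get $H^*(\cP)\simeq H^*(\bP^\theta_{\alpha'})$, compatibly with the tautological classes. Thus $\xi\in I_{\alpha'}$.

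\subsubsection{The general case}
Adding a puncture with a one step flag does not change $\cX_1$, so we may assume that $k\geqslant2$. Refine $\alpha$ to a regular type, and perturb $\theta$ to a generic element for this type. Let $\tilde\cX_1$ be the corresponding variety. It is local.

Let $\pi:Y\to\cX_1$ be the bundle of complete flags in the $\cL_j$. There is a closed embedding $\iota:Y\to\tilde\cX_1$. Its image is the locus where each $c_s$ acts trivially on the graded pieces of the coarse flag. The logarithm of this action is a section of a vector bundle whose rank is the codimension of $Y$, and whose restriction to $Y$ is $\Omega_{Y/\cX_1}$. Therefore
\begin{equation}\label{springer}
\pi_*\iota^*\iota_*\pi^*=\pm\prod_j\alpha_j!.
\end{equation}
By Lemma \ref{lem:germ}(a),(b), the map $\iota_*\pi^*$ takes $K(\cX_1)$ into $K(\tilde\cX_1)=0$. It is injective by \eqref{springer}. So $\cX_1$ is local.\qed

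\subsection{Proof of Theorem 1}
By Proposition \ref{prop:sigma} and Theorem 2, the map $\sigma$ is an isomorphism of bigraded rings $H\to\cH(\fM)^\taut$. By Proposition \ref{prop:H}, the ring $H$ is isomorphic both to $H^*(\cX)$ and to $\gr^WH^*(\cX)$.

The form $\sigma(\omega)$ is closed, because it is the germ of a logarithmic form. The variety $\fM$ is connected, since $\fL$ is a fiber of the projective morphism $\cX_1\to\cY$ and $\dim H^0(\fM)\leqslant 1$ by \cite{CB}. So the argument leading to \eqref{HL} shows that $\sigma(\omega)$ is nondegenerate.\qed

\subsection{Closed surfaces}
Let $\bM_{n,\delta}$ be the moduli space of stable Higgs bundles of rank $n$ and degree $\delta$ on $C$. We have $H^*(\cX_{n,\delta})=H^*(\bM_{n,\delta})$. For a family $\cE$ of bundles on $C$, consider the slant products of $c_1(\cE)$ with $H_1(C)$, and the K\"unneth components of the terms of degree $\geqslant4$ in $\ch(\cE)\exp(-c_1(\cE)/n)$. Let $\bbD_0$ be the free graded commutative algebra on the corresponding symbols. It surjects onto $H^*(\bM_{n,\delta})$ by \cite{Ma}.

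Take $k=1$ and $\alpha=(n-1,1)$, with $\theta_2>\theta_1$, and normalize the line bundle $\cL_2$ to be trivial. Then $\fM=\fM_g(n)$, and $e=c_{n-1}(\cL_1)$. Expanding the above classes for families of degree $0$ gives a homomorphism $\varkappa:\bbD_0\to\bbD$. We put $\sigma_0=\sigma\circ\varkappa$.

\begin{proof}[Proof of Theorem 3]
Choose $\bar\theta_2>\bar\theta_1$ close to $-\delta/n$ with $\bar\theta\cdot\alpha=-\delta$, using an interval which contains both. Put $\nu=(0,\delta)$ and $\theta=\bar\theta+\nu$. Then $\bM^\theta_0$ parametrizes objects of degree $\delta$.

The locus where the residue vanishes is the bundle of lines in the fiber at $p_1$ over $\bM_{n,\delta}$. It is cut out by a regular section of $\cL_1^*$, so its class is $\pm e$. As in \eqref{springer}, an element $f\in\bbD_0$ vanishes on $\bM_{n,\delta}$ if and only if $ef$ vanishes on $\bM^\theta_0$.

The generators of $\bbD_0$ do not change under the formal twist of $\cE$ by $\cO(-\frac\delta np_1)$. So, by \eqref{chtheta}, the value of $f$ on $\bM^\theta_0$ is $\tau^\theta(T_{\nu'}\varkappa f)$, where $\nu'=\nu-\frac\delta n(1,1)\in\ft$. The automorphism $T_{\nu'}$ fixes $e$ and preserves $I$. Thus $f$ vanishes on $\bM_{n,\delta}$ if and only if $e\,\varkappa f\in I$. By Theorem 1 this means that $e\,\sigma_0(f)=0$.
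\end{proof}

\begin{remark}\label{rk:open}
By Theorem 1 and (R3), the ring \eqref{extremal} has dimension at least $\bbH_\alpha(-1,1)$. It is natural to ask whether equality holds, that is, whether \eqref{extremal} is generated by tautological classes. We leave this open.
\end{remark}

\appendix
\section{The nilpotent cone}

We prove Proposition \ref{prop:span}. So $\alpha$ is regular, $k\geqslant2$ and $\theta$ is generic. Let $\Nil$ be the zero fiber of the Hitchin map. It is the core of $\bM^\theta$, hence $H_*(\Nil)=H_*(\bM^\theta)$.

\subsection{The fixed points}
A fixed point is a graded Higgs bundle $E=E_1\oplus\dots\oplus E_l$, with all $E_i\neq0$ and $\Phi(E_i)\subseteq E_{i-1}\otimes\Omega_C(D)$. Let $\cF$ be the smooth projective variety of fixed points for which the $E_i$ have given types and degrees. For $l=1$ we get $\cN^\theta$.

For $E,E'\in\cF$, let $\cC_w(E,E')$ be the two term complex, with differential induced by the Higgs fields, from parabolic maps $E\to E'$ of degree $w$ to strongly parabolic maps $E\to E'\otimes\Omega_C(D)$ of degree $w-1$. By Serre duality, $\bbH^2\cC_w(E,E')$ is dual to $\bbH^0\cC_{1-w}(E',E)$. A nonzero morphism of stable objects is invertible, so it has degree $0$. Hence
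\begin{equation}\label{H2}
\bbH^2\cC_w(E,E')=0\qquad\text{for }w\neq1.
\end{equation}

\begin{lemma}\label{lem:diag}
The ring $H^*(\cF)$ is generated by the classes $c_1(\cL_j)$ and the K\"unneth components of the $\ch(\cE_i)$. In particular, $\cF$ is connected.
\end{lemma}

\begin{proof}
We use Beauville's argument \cite{Be}. By \eqref{H2}, the direct image of $\cC_0$ to $\cF\times\cF$ is a map of vector bundles $\mathcal K^0\to\mathcal K^1$. It fails to be injective exactly on the diagonal, whose codimension $1-\chi(\cC_0)$ is the expected one. By the Porteous formula, a Chern class of $\mathcal K^1-\mathcal K^0$ is a positive combination of the components of the diagonal. So it acts on $H^*(\cF)$ by an invertible operator. By Riemann--Roch, its K\"unneth components lie in the given subring. Hence this subring is $H^*(\cF)$.
\end{proof}

The case $l=1$ is Proposition \ref{prop:span}(a).

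\subsection{Filtrations}
Let $W_\cF\subseteq\Nil$ be the set of points whose limit at $\infty$ lies in $\cF$. It is an affine bundle over $\cF$. A finite increasing filtration $G$ of $E$ by subbundles is \emph{admissible} if $\Phi(G_i)\subseteq G_{i-1}\otimes\Omega_C(D)$ for all $i$. Put $m(G)=\sum_i\pdeg G_i$. By the Rees construction, a point lies in $W_\cF$ if and only if it has an admissible filtration whose associated graded lies in $\cF$, see \cite[sec.~3]{HH}. The number $m(G)$ for this filtration depends only on $\cF$. We denote it by $m(\cF)$.

\begin{lemma}\label{lem:max}
Let $G$, $G'$ be admissible filtrations of $E$, with $\gr G$ stable. Then $m(G')\leqslant m(G)$, with equality only if $G'$ is a shift of $G$.
\end{lemma}

\begin{proof}
For $c\in\bbZ$, put $R_c=\bigoplus_i(G'_{i+c}\cap G_i)/(G'_{i+c}\cap G_{i-1})$, with its subquotient parabolic structure. It is a parabolic Higgs bundle with an injective morphism to $\gr G$. So $\pdeg R_c\leqslant0$, with equality only if $R_c$ is $0$ or $\gr G$. Since $m(G)=-\sum_ii\,\pdeg(G_i/G_{i-1})$, additivity of the parabolic degree gives
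$$\sum_c\pdeg R_c=m(G')-m(G).$$
This proves the inequality. If equality holds, there is $c$ with $R_{c-1}=0$ and $R_c=\gr G$. The first condition gives $G'_{i+c}\subseteq G_i$ for all $i$. The second one shows that their ranks agree.
\end{proof}

\subsection{Deforming the strata}
Fix $\cF$, and fix $a\in H^0(\Omega_C(p_1+p_2))$ with residue $1$ at $p_1$. For $j\in J_s$, let $i(j)$ be the index such that $L_j$ occurs in $E_{i(j)}$ on $\cF$. Put $\lambda_j=i(j)\operatorname{res}_{p_s}(a)$. Then $\lambda\in\ft$.

Let $Q$ be the scheme of triples $(t,E,G)$, where $t\in\bbA^1$, $E\in\bM^\theta_{t\lambda}$, and $0=G_0\subset G_1\subset\dots\subset G_l=E$ is a flag of subsheaves, such that
\begin{itemize}
\item $G_i$ has the rank and degree of $E_1\oplus\dots\oplus E_i$ on $\cF$,
\item $(\Phi-i\,t\,a)(G_i)\subseteq G_{i-1}\otimes\Omega_C(D)$,
\item for each step $V$ of the flag at $p_s$, the kernel of $G_i|_{p_s}\to E_{p_s}/V$ has dimension at least its value on $\cF$.
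\end{itemize}
The characteristic polynomial of $\Phi$ depends only on $t$. Since the Hitchin map and the relative Quot schemes are proper, $Q$ is proper over $\bbA^1$.

Let $(0,E,G)\in Q$. The saturation of $G$ is admissible. Saturating $G_i$ by length $r$ at $p_s$ adds $r$ to its degree and lowers each of the above kernel dimensions by at most $r$. The weights at $p_s$ differ by less than $1$. So the saturation has $m\geqslant m(\cF)$, with equality only if the $G_i$ are subbundles of the same types as on $\cF$. By Lemma \ref{lem:max} we get
\begin{equation}\label{triangular}
\operatorname{im}(Q_0\to\Nil)\subseteq W_\cF\cup\bigcup_{m(\cF')>m(\cF)}W_{\cF'}.
\end{equation}
The same lemma shows that $Q_0\to\Nil$ is bijective over $W_\cF$. Being proper, it is a homeomorphism there. Order the components $\cF$ by decreasing $m$. By \eqref{triangular}, the union of the $W_\cF$ over each initial segment is closed.

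Next, $Q\to\bbA^1$ is smooth at the points of $Q_0$ over $\cF$. Indeed, near such a point the $G_i$ are subbundles in constant position relative to the flags. Locally on $C$ we can split all the filtrations and deform $\Phi$ by adding $i\,t\,a$ on the $i$-th summand. So the obstructions lie in $\bigoplus_{w\leqslant0}\bbH^2\cC_w(E,E)$, which is zero by \eqref{H2}.

Let $Z$ be the irreducible component of $Q$ through such a point. It is proper and flat over $\bbA^1$, and the cycle $[Z_0]$ contains $W_\cF$ with multiplicity one. The sheaves $G_i$ are flat over $Z$. So, by Lemma \ref{lem:diag}, each class in $H^*(W_\cF)=H^*(\cF)$ is the restriction of a class $c\in H^*(Z)$. Let $\gamma_{\cF,c}\in H_*(\Nil)$ be the direct image of $c\cap[Z_0]$.

By \eqref{triangular}, the class $\gamma_{\cF,c}$ is supported on the initial segment ending with $\cF$. Its restriction to the Borel--Moore homology of $W_\cF$ is $c\cap[W_\cF]$, which is arbitrary. By induction on the segment, the classes $\gamma_{\cF,c}$ span $H_*(\Nil)$.

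If $l=1$, then $\gamma_{\cF,c}$ is supported on $\cN^\theta$. Assume that $l>1$. The cycles $[Z_0]$ and $[Z_1]$ are homologous in $Z$. So, in $H_*(\bM^\theta)$, the class $\gamma_{\cF,c}$ is a sum of direct images from resolutions $V$ of the components of $Z_1$. Put $S=\{j\in J_1\,;\,i(j)=1\}$. It is proper and nonempty, and it is the set of $j\in J_1$ with $\lambda_j=1$. Over $Z_1$ the saturation of $G_1$ is an invariant subbundle of rank $|S|$ on which $\Phi=a$. Hence its type restricts to $1_S$ on $J_1$, and each map $V\to\bM^\theta_\lambda$ is split. This proves Proposition \ref{prop:span}(b).\qed

\end{document}
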